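\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\qa}{\mathsf a}
\newcommand{\qb}{\mathsf b}
\newcommand{\qc}{\mathsf c}
\newcommand{\bh}{\mathbf h}
\newcommand{\bd}{\mathbf d}
\newcommand{\bff}{\mathbf f}

\title{A power saving for generalized Sidon sets in the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every fixed $g$, every $B_2[g]$ set $A\subseteq\{1^2,\ldots,N^2\}$ satisfies
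\[
|A|\ll_g N^{1-c_g}
\]
for some $c_g>0$. The same holds when differences, rather than sums, have multiplicity at most $g$. This improves the bound $N\exp(-c\log N/\log\log N)$ of Croot, Mao, Pohoata, Sheffer, and Yip. It follows that $B_2[g]$ subsets of size $N^{1-o(1)}$ exist exactly when $g\to\infty$.

More generally, let $Q$ be a nondegenerate binary quadratic form divisible by neither variable. We show that, on any product set in $[N]^2$ of density $\delta\ge N^{-c(Q,k)}$, at least $\delta^kN^{2-o(1)}$ values of $Q$ are attained $k$ or more times. For $x^2\pm y^2$ this count is sharp. The main ingredient is an inverse theorem, with polynomial bounds, for averages over rational rotations.
\end{abstract}

\maketitle

\section{Introduction}

The first $N$ squares narrowly fail to have bounded additive multiplicity. By the divisor bound, a nonzero integer has at most $\exp(O(\log N/\log\log N))$ representations as a sum or difference of two of them. It is natural to ask by what factor they must be thinned to make the multiplicity bounded.

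The combinatorial large sieve of Croot, Mao, Pohoata, Sheffer, and Yip \cite{CMPSY} shows that a factor of this same shape is necessary. Their bounds depend polynomially on the multiplicity. No bound of that kind can give more, since it also applies to the full set of squares. In this paper we use higher order Fourier analysis to show that, for each fixed multiplicity, a power of $N$ is necessary.

\subsection{Generalized Sidon sets in the squares}
A set $A\subseteq\Z$ is a \emph{$B_2[g]$ set} if every integer has at most $g$ representations $a+a'$ with $a\le a'$ in $A$. The $B_2[1]$ sets are the \emph{Sidon sets}. We write $r_{A-A}(n)$ for the number of pairs $(a,a')\in A^2$ with $a-a'=n$, and we put $\mathcal S_N=\{1^2,\ldots,N^2\}$.

Alon and Erd\H os \cite{AE} asked whether $\mathcal S_N$ contains a Sidon set of size $N^{1-o(1)}$. They found one of size $N^{2/3-o(1)}$, and Lefmann and Thiele \cite{LT} removed the $o(1)$. For fixed $g$, a construction of Cilleruelo \cite{Cil}, sharpened in the logarithmic factor by Bosio, Riblet, and Tarr \cite{BRT}, gives $B_2[g]$ subsets of $\mathcal S_N$ of size
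\begin{equation}\label{eq:lower}
N^{1-\frac1{2g+1}}(\log N)^{-O_g(1)}.
\end{equation}
In the other direction, \cite[Corollary 1.2, Theorem 1.6, and Corollary 2.3]{CMPSY} give
\begin{equation}\label{eq:old}
|A|\ll_g N\exp\left(-c\frac{\log N}{\log\log N}\right)
\end{equation}
whenever the sums, or the nonzero differences, of $A\subseteq\mathcal S_N$ have multiplicity at most $g$. Our main result is a power saving in all these cases.

\begin{theorem}\label{thm:main}
For every integer $g\ge1$ there is $c_g>0$ with the following property. Suppose that $A\subseteq\mathcal S_N$ is a $B_2[g]$ set, or that $A\subseteq\mathcal S_N$ satisfies $r_{A-A}(n)\le g$ for all $n\neq0$. Then
\[
|A|\ll_g N^{1-c_g}.
\]
\end{theorem}

For $g=1$, a power saving has been announced in \cite[Remark 1.1]{DS}. We do not use that statement and claim no priority for that case. For $g\ge2$, we know of no earlier bound of a stronger shape than \eqref{eq:old}. The general case cannot be reduced to $g=1$ by partitioning, since a $B_2[g]$ set of size $n$ may need $\gg n^{1/3}$ Sidon sets to cover it \cite{AE}.

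Together with \eqref{eq:lower} and monotonicity in $g$, Theorem~\ref{thm:main} answers the question of Alon and Erd\H os for the whole range of multiplicities.

\begin{corollary}
Let $g=g(N)\ge1$. The largest $B_2[g]$ subset of $\mathcal S_N$ has size $N^{1-o(1)}$ if and only if $g(N)\to\infty$.
\end{corollary}

\subsection{Binary quadratic forms}
We deduce Theorem~\ref{thm:main} from a counting theorem. Throughout the paper,
\[
Q(x,y)=\qa x^2+\qb xy+\qc y^2,\qquad D=\qb^2-4\qa\qc,
\]
where the coefficients are integers.

\begin{theorem}\label{thm:count}
Suppose that $\qa\qc D\ne0$, and let $k\ge1$. There is $c=c(Q,k)>0$ such that the following holds as $N\to\infty$. If $A_1,A_2\subseteq[N]$ and $|A_1||A_2|=\delta N^2$ with $\delta\ge N^{-c}$, then at least
\[
\delta^kN^{2-o(1)}
\]
nonzero integers have $k$ or more representations $Q(x,y)$ with $(x,y)\in A_1\times A_2$.
\end{theorem}

To obtain Theorem~\ref{thm:main}, put $A_1=A_2=\{n\in[N]:n^2\in A\}$. Take $Q=x^2+y^2$ and $k=2g+1$ for sums, and $Q=x^2-y^2$ and $k=g+1$ for differences. For fixed multiplicity, Theorem~\ref{thm:count} also gives a power saving in the quadratic case of \cite[Theorem 1.11]{CMPSY}.

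The count is sharp for $Q=x^2\pm y^2$. Indeed, distinct representations of one integer then differ in both coordinates. Hence independent random sets $A_1,A_2$ give at most $\delta^kN^{2+o(1)}$ such integers on average. The hypothesis $\qa\qc\ne0$ is also needed. If $\qc=0\neq D$ and $A_1$ is the set of primes in $[N/2,N]$, then for large $N$ no nonzero integer has three representations.

\subsection{The method}
We look for representations $\theta_1w,\ldots,\theta_kw$, where the $\theta_i$ are rational rotations preserving $Q$. For fixed rotations, this is a system of $2k$ linear forms in two variables. Such a system is sensitive to polynomial phases of degree up to $2k-2$. We show that, after averaging over the rotations, only the phases $e(\alpha n^2+\beta n)$ matter, and that this holds with polynomial bounds.

On combinations of these phases, the count satisfies a Cauchy--Schwarz inequality. We transfer this inequality to arbitrary bounded functions by showing that a violation would persist on a structured approximation to an eigenvector.

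The proof draws on several known ideas. Concatenation of box norms is due to Tao and Ziegler \cite{TZ}; for polynomial bounds, see \cite{PP,KKL}. Changing a box norm one direction at a time is in the spirit of \cite{FK}. The strategy of degree lowering comes from work of Peluse and Prendiville \cite{PP}, although our mechanism is different. We also use the passage to dual functions called stashing in \cite{Man}, Gowers's treatment of the $U^3$ norm \cite{G01}, a variant of the symmetry argument of Green and Tao \cite{GT08}, and a Hahn--Banach decomposition as in \cite{G10}.

\medskip
\textbf{Notation.} We write $[N]=\{1,\ldots,N\}$, $\T=\R/\Z$, and $e(x)=e^{2\pi ix}$. The distance to zero in $\T$ or $\T^2$ is $\|\cdot\|$. A \emph{function on $[N]$} is a function on $\Z$ supported in $[N]$. We put
\[
\langle u,v\rangle=\frac1N\sum_xu(x)\overline{v(x)},\qquad
\widehat u(\xi)=\frac1N\sum_xu(x)e(-\xi x),\qquad
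\Delta_hu(x)=u(x+h)\overline{u(x)},
\]
and we normalize $L^p$ norms in the same way. Also $\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_s}$ and $(u\otimes v)(x,y)=u(x)v(y)$. The letters $c,C$ denote positive constants that may change from line to line.

\medskip
\textbf{Organization of the paper.} Section~\ref{sec:setup} introduces the counting operator and reduces Theorem~\ref{thm:count} to a positivity statement. Section~\ref{sec:box} treats box norms along progressions. The inverse theorem is proved in Section~\ref{sec:inverse}, and the positivity statement in Section~\ref{sec:pos}. Section~\ref{sec:end} records what remains open.

\section{Rational rotations and a counting operator}\label{sec:setup}

\subsection{Conventions and standard tools}
Fix $Q$ with $\qa\qc D\neq0$, and fix an upper bound $k_0$ for $k$. All constants may depend on $Q$ and $k_0$. We let $N\to\infty$ along a sequence, and all other objects may depend on $N$.

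We write $X\lesssim Y$ for $|X|\le N^{o(1)}Y$. A quantity is \emph{negligible} if it is $O(N^{-c})$ for some fixed $c>0$. An event is \emph{large}, or holds for \emph{many} choices, if it has probability $\gtrsim1$. Two functions \emph{correlate} if their normalized inner product is $\gtrsim1$ in absolute value.

A quantity that is not negligible is $\gtrsim1$ in absolute value along a subsequence. An estimate proved for all sequences is uniform, because it applies to a worst case for each $N$. We use both observations freely.

Put $H=\lfloor N^\sigma\rfloor$. Every power $H^{O(1)}$ below has exponent bounded in terms of $k_0$ alone. We fix $\sigma>0$ so small that all these powers are at most $N^{1/10}$.

Besides the large sieve and the fundamental lemma of sieve theory \cite{FI}, we need the following facts.

\begin{itemize}
\item[(D)] An integer $0<|n|\le N^{O(1)}$ has $\lesssim1$ divisors. It has $\lesssim1$ representations, with variables of size $N^{O(1)}$, by a fixed binary quadratic form of nonzero discriminant.

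\item[(W)] (Weyl's inequality, \cite[Proposition 2.2]{GT14}.) Let $\Phi=\sum\alpha_{\mathbf i}x^{\mathbf i}$ be a real polynomial of bounded degree in boundedly many variables. Let $I_j\subseteq[-N_j,N_j]$ be intervals, with $N_j\ge N^c$. If $|\sum_{x\in\prod I_j}e(\Phi(x))|\gtrsim\prod N_j$, then some $1\le q\lesssim1$ satisfies $\|q\alpha_{\mathbf i}\|\lesssim\prod N_j^{-i_j}$ for all $\mathbf i\ne0$.

\item[(V)] (Vinogradov's lemma, \cite[Lemma 3.2]{GT12}.) Let $X\ge N^c$ and let $\eps$ be negligible. If $\|\alpha x+\beta\|\le\eps$ for $\gtrsim X$ integers $|x|\le X$, then $\|q\alpha\|\lesssim\eps/X$ for some $1\le q\lesssim1$.

\item[(G)] Let $f$ be a $1$-bounded function on $[N]$, and let $M$ be a prime with $4N<M\lesssim N$. Suppose that $S\subseteq(-N,N)$ has size $\gtrsim N$ and that $\phi:S\to M^{-1}\Z/\Z$ satisfies $|\widehat{\Delta_xf}(\phi(x))|\gtrsim1$ on $S$. Then the graph of $\phi$ contains $\gtrsim N^3$ additive quadruples \cite[Proposition 6.1]{G01}. By the Balog--Szemer\'edi--Gowers and Pl\"unnecke--Ruzsa theorems \cite{TV}, the graph therefore has a subset $X$ with $|X|\gtrsim N$ and $|X+X-X|\lesssim N$.
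\end{itemize}

\begin{lemma}\label{lem:typical}
Let $R$ be a fixed nonzero integer polynomial of degree $l$ in $n$ variables, and let $0<|d|\le N$. Every $E\subseteq[2H]^n$ of size $\gtrsim H^n$ has a subset of size $\gtrsim H^n$ on which $|R|\gtrsim H^l$ and $\gcd(R,d)\lesssim1$.
\end{lemma}

\begin{proof}
Let $a\ne0$ be the coefficient of a monomial of degree $l$. On any grid $E_1\times\cdots\times E_n$ with $|E_i|=l+1$, divided differences give
\[
a=\sum_xR(x)/\pi_x.
\]
Here $x$ runs over some of the grid points, and each $\pi_x$ is a product of $l$ nonzero differences within the sets $E_i$.

If a set has density $\eta$ in a cube of side $T$, then by H\"older's inequality a random grid lies in it with probability at least $\eta'=\eta^{(l+1)^n}$. If $T\ge C/\eta'$, the set therefore contains a grid whose differences are all $\gg\eta'T$.

Apply this with $T=2H$ to the half of $E$ on which $|R|$ is smallest. It follows that $|R|\gtrsim H^l$ on the other half. By (D), that half has a subset of size $\gtrsim H^n$ on which $\gcd(R,d)$ is constant. By averaging over small cubes, this subset contains a grid of diameter $\lesssim1$. The constant divides $a\prod_x\pi_x$, so it is $\lesssim1$.
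\end{proof}

\subsection{Rational rotations}
Put
\[
J=\begin{pmatrix}\qb&2\qc\\-2\qa&-\qb\end{pmatrix},
\]
so that $J^2=D$. The matrices $\gamma=r_1+r_2J$ commute with one another. With $\bar\gamma=r_1-r_2J$, we have
\[
\gamma\bar\gamma=\det\gamma=r_1^2-Dr_2^2,\qquad Q(\gamma w)=(\det\gamma)Q(w).
\]
Thus $\theta_\gamma=\bar\gamma\gamma^{-1}$ preserves $Q$. We write $\ell_1=(1,0)$ and $\ell_2=(0,1)$, so that $\ell_1\gamma,\ell_2\gamma$ are the rows of $\gamma$.

Let $\G$ consist of those $\gamma=r_1+r_2J$ for which
\[
H\le r_1\le2H,\qquad1\le r_2\le H/(2\|J\|_{\rm op}),\qquad\gcd(r_1,r_2)=1,
\]
and $\det\gamma$ has no prime factor below $H^{c_0}$. For a small constant $c_0>0$, the fundamental lemma gives $|\G|\gg H^2/(\log H)^2$. (After sieving, the gcd condition removes only $O(H^{2-c_0})$ pairs.)

A prime $p$ divides $\det\gamma$ for $O(H^2/p+H)$ pairs. Hence the probability that $p\mid\det\gamma$ for a random $\gamma\in\G$ is negligible, uniformly in $p$. Call a tuple from $\G$ \emph{coprime} if its determinants are pairwise coprime. All but a negligible proportion of tuples of bounded length are coprime. We write $\E'$ for an average over tuples in which the other tuples contribute zero.

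Let $\Gamma$ be the product of a coprime $m$-tuple, with some factors possibly conjugated. Then $|\Gamma z|\asymp H^m|z|$, and the rows of $\Gamma$ have length $\asymp H^m$. These rows are primitive. Indeed, modulo a prime $p\mid\det\Gamma$, exactly one factor is singular and that factor is nonzero, so $\Gamma\not\equiv0$. Since $p\nmid2\qa\qc$, a matrix $r_1+r_2J$ with a zero row modulo $p$ is zero modulo $p$. Consequently, if $z$ is uniform in a square of side $Y\ge H^m$, then
\begin{equation}\label{eq:spread}
\max_x\mathbb P(\ell_i\Gamma z=x)\ll\frac1{H^mY}\qquad(i=1,2).
\end{equation}

For a coset $\mathcal L$ of a sublattice of index $d$ in $\Z^2$, put $\Av_{\mathcal L}F=dN^{-2}\sum_{w\in\mathcal L}F(w)$.

\begin{lemma}\label{lem:lattice}
Let $u$ be $1$-bounded and supported in $[-CN,CN]$. For $\Gamma$ as above, put
\[
\mathcal E(\Gamma,u)=\sup_{v,w_0}\left|\Av_{w_0+\Gamma\Z^2}(u\otimes v)-\Av_{\Z^2}(u\otimes v)\right|,
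\]
where $v$ ranges over functions of the same kind. Then $\E'\mathcal E(\Gamma,u)$ is negligible.
\end{lemma}

\begin{proof}
Let $d=\det\Gamma$. The group $\{\xi\in\T^2:\xi\Gamma=0\}$ has order $d$. As the rows of $\Gamma$ are primitive, each coordinate maps this group bijectively onto $d^{-1}\Z/\Z$. Fourier expansion and Cauchy--Schwarz give
\[
\mathcal E(\Gamma,u)^2\ll\sum_{0<a<d}|\widehat u(a/d)|^2.
\]
A given nonzero fraction lies in $d^{-1}\Z/\Z$ with negligible probability. By the large sieve, the sum of $|\widehat u|^2$ over all reduced fractions with denominator at most $\sqrt N$ is $O(1)$.
\end{proof}

\subsection{The counting operator}
For $(\gamma_1,\ldots,\gamma_k)\in\G^k$, write $\Gamma=\gamma_1\cdots\gamma_k$ and $\theta_i=\theta_{\gamma_i}$. For functions $F_i$ supported in $[N]^2$, define
\[
\Lambda_k(F_1,\ldots,F_k)=\E'\Av_{w\in\Gamma\Z^2}\prod_{i=1}^kF_i(\theta_iw).
\]
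When $F_i=f_{2i-1}\otimes f_{2i}$, we also write this as
\begin{equation}\label{eq:Lambda}
\Lambda_k(f_1,\ldots,f_{2k})=\E'\,\frac{\det\Gamma}{N^2}\sum_{z\in\Z^2}\prod_{j=1}^{2k}f_j(L_jz).
\end{equation}
Here $L_{2i-1},L_{2i}$ are the rows of $\theta_i\Gamma=\bar\gamma_i\prod_{j\ne i}\gamma_j$. Only $|z|\ll N/H^k$ contributes, and each \emph{term} $(\gamma_1,\ldots,\gamma_k,z)$ has weight $\lesssim N^{-2}$.

Distinct elements of $\G$ are not proportional. So, in a coprime tuple, $\bar\gamma_i\gamma_j-\gamma_i\bar\gamma_j$ is a nonzero multiple of $J$ whenever $i\ne j$. Hence $\theta_i-\theta_j$ is invertible.

\begin{theorem}[Inverse theorem]\label{thm:inverse}
Let $f_1,\ldots,f_{2k}$ be $1$-bounded functions on $[N]$ with $|\Lambda_k(f_1,\ldots,f_{2k})|\gtrsim1$. Then every $f_j$ correlates with a quadratic phase $e(\alpha n^2+\beta n)$.
\end{theorem}

We use the inverse theorem to prove the following inequalities.

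\begin{proposition}[Positivity]\label{prop:pos}
Let $A_1,A_2\subseteq[N]$. Put $F=1_{A_1\times A_2}$, $\delta=|A_1||A_2|/N^2$, and $\lambda_k=\Lambda_k(F,\ldots,F)$. Uniformly in $A_1,A_2$, we have
\[
\lambda_m^2\le C\lambda_{2m}+O(N^{-c}),\qquad
\lambda_{m+1}^2\le\delta\lambda_{2m+1}+O(N^{-c}),
\]
whenever $m\ge1$ and the indices involved are at most $k_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:count}, assuming Proposition~\ref{prop:pos}]
Lemma~\ref{lem:lattice} gives $\lambda_1=\delta+O(N^{-c})$. If $\delta\ge N^{-c'}$ with $c'$ sufficiently small, induction gives $\lambda_k\gg\delta^k$ for all $k\le k_0$.

The terms of \eqref{eq:Lambda} with $Q(z)=0$ contribute $O(H^k/N)$. Thus there are $\gtrsim\delta^kN^2$ nonzero terms with $n=(\det\Gamma)Q(z)\ne0$. Each gives $k$ distinct representations $n=Q(\theta_i\Gamma z)$ from $A_1\times A_2$. By (D), each $n$ arises from $\lesssim1$ terms.
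\end{proof}

\section{Box norms along progressions}\label{sec:box}

In this section $s\ge2$ is bounded, $f$ is a $1$-bounded function on $[N]$, and $\bd=(d_1,\ldots,d_s)$ has nonzero integer entries of size $H^{O(1)}$. Define
\[
\|f\|_{\bd}^{2^s}=\frac{|d_1\cdots d_s|}{N^{s+1}}\sum_x\sum_{h_i\in d_i\Z}\Delta_\bh f(x),\qquad\|f\|_{U^s}=\|f\|_{(1,\ldots,1)}.
\]
If $M>2N$ is a multiple of every $d_i$ and we regard $f$ as a function on $\Z/M\Z$, then
\begin{equation}\label{eq:cyclic}
\E_{x\in\Z/M\Z}\,\E_{h_i\in d_i\Z/M\Z}\,\Delta_\bh f(x)=(N/M)^{s+1}\|f\|_\bd^{2^s}.
\end{equation}

A function $\Phi$ on $\Z$ has \emph{type $\bd$} if $\Phi(x_1+\cdots+x_s)$ is a convex combination of products $b_1\cdots b_s$, where each $b_i$ is a $1$-bounded function on $\Z^s$ with period $d_i$ in $x_i$. Products of functions of type $\bd$ have type $\bd$. Linear phases have every type.

We recall the box Cauchy--Schwarz inequality. If each $b_i$ is $1$-bounded and independent of $t_i$, then
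\begin{equation}\label{eq:boxcs}
\Big|\E_{\mathbf t}\,U(\mathbf t)\prod_ib_i(\mathbf t)\Big|^{2^s}\le\E_{\mathbf t^0,\mathbf t^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}U(t_1^{\omega_1},\ldots,t_s^{\omega_s}),
\end{equation}
where $\mathcal C$ is complex conjugation. Since $s\ge2$, a cutoff in a single variable can always be absorbed into one of the $b_i$.

\begin{lemma}\label{lem:box}
\emph{(a)} If $\|f\|_\bd\gtrsim1$, then $f$ correlates with a function of type $\bd$.

\emph{(b)} Let $T_i|d_i|=N^{1+o(1)}$. Let $y$ be a random parameter, and let $x_y$ be an integer whose point probabilities are $\lesssim1/N$. Suppose that
\[
\E_y\Big|\E_{t_i\in[T_i]}f(x_y+d_1t_1+\cdots+d_st_s)\prod_ib_{i,y}(\mathbf t)\Big|\gtrsim1,
\]
where $b_{i,y}$ is $1$-bounded and independent of $t_i$. Then $\|f\|_\bd\gtrsim1$.
\end{lemma}

\begin{proof}
(a) Take $M\asymp N$ in \eqref{eq:cyclic}. Then $f$ correlates with the $M$-periodic function
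\[
\Phi(x)=\E_{h_i\in d_i\Z/M\Z}\prod_{\omega\ne0}\mathcal C^{|\omega|-1}f(x+\omega\cdot\bh).
\]
Substitute $x=\sum x_i$ and $h_i=y_i-x_i+(x_i\bmod d_i)$, with $y_i\in d_i\Z/M\Z$. Every factor with $\omega_i=1$ then has period $d_i$ in $x_i$.

(b) Choose a common multiple $M\lesssim N$ of the $d_i$ with $M>2N+4\sum T_i|d_i|$. Discard those $y$ with $|x_y|>N+\sum T_i|d_i|$, which contribute nothing. We may then regard $f$ as a function on $\Z/M\Z$. Extend the range of $t_i$ to $[M/|d_i|]$, absorb the cutoffs, and apply \eqref{eq:boxcs}. Its right side is nonnegative, so we may replace $x_y$ by a uniform element of $\Z/M\Z$ at a cost of $N^{o(1)}$. The result is the left side of \eqref{eq:cyclic}.
\end{proof}

The next lemma removes the moduli. It is important that it does not increase $s$.

\begin{lemma}[Concatenation]\label{lem:concat}
Let $R_1,\ldots,R_s$ be fixed integer polynomials in $n$ variables. Suppose that, for many $\mathbf p\in[2H]^n$, the numbers $d_i=R_i(\mathbf p)$ are nonzero and $\|f\|_\bd\gtrsim1$. Then $\|f\|_{U^s}\gtrsim1$.
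\end{lemma}

\begin{proof}
Write $d_i'=R_i(\mathbf p')$. We show that
\begin{equation}\label{eq:onestep}
\|f\|_{(1,d_2d_2',\ldots,d_sd_s')}\gtrsim1\quad\text{for many }(\mathbf p,\mathbf p').
\end{equation}
This is a hypothesis of the original form, and entries equal to $1$ stay equal to $1$. Applying the step to each index in turn therefore proves the lemma.

Let $U(\mathbf x)=f(x_1+\cdots+x_s)$ on the box $[-sN,N]\times[N]^{s-1}$. Every element of $[N]$ occurs equally often as a sum there. Write $\mathbf x_*=(x_2,\ldots,x_s)$.

For each of the given $\mathbf p$, Lemma~\ref{lem:box}(a) shows that $U$ correlates with a product $b_1b$, where $b=b_2\cdots b_s$ and $b_i$ has period $d_i$ in $x_i$. Let $a$ be the conditional expectation of $U\bar b$ given $x_1\bmod d_1$ and $\mathbf x_*$. Then $\E\,U\overline{ab}=\E|a|^2\gtrsim1$. Averaging over $\mathbf p$ and applying Cauchy--Schwarz, we get
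\[
|\E\,ab\,\overline{a'b'}|\gtrsim1
\]
for many pairs $(\mathbf p,\mathbf p')$. By Lemma~\ref{lem:typical}, we may also assume that $\gcd(d_1,d_1')\lesssim1$.

Fix such a pair and expand the definition of $a$. This gives $\E_{y\equiv x_1\,(d_1)}S(y,x_1)\gtrsim1$, where
\[
S(y,x_1)=\left|\E_{\mathbf x_*}(U\bar b)(y,\mathbf x_*)\,(b\,\overline{a'b'})(x_1,\mathbf x_*)\right|.
\]
By the Chinese remainder theorem, the pair $(y,x_1\bmod d_1')$ has point probabilities $\lesssim1/(N|d_1'|)$. Hence there are a residue $r$ and a function $x_1(y)\equiv r\pmod{d_1'}$ with $\E_yS(y,x_1(y))\gtrsim1$.

Now $a'(x_1(y),\mathbf x_*)$ is independent of $y$. Every other factor besides $U$ has period $d_id_i'$ in $x_i$ for some $i\ge2$. This includes the phase, depending on $y$, that removes the absolute value. Absorb the cutoffs of the box, and shift $(y,\mathbf x_*)$ by $(t_1,d_2d_2't_2,\ldots,d_sd_s't_s)$, each shift ranging up to size $N$. Lemma~\ref{lem:box}(b) gives \eqref{eq:onestep}.
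\end{proof}

\section{An inverse theorem with polynomial bounds}\label{sec:inverse}

In this section we prove Theorem~\ref{thm:inverse}. For $k=1$ it follows from Lemma~\ref{lem:lattice}, so let $k\ge2$. Call a function \emph{active} if it is one of $2k$ functions on $[N]$, all $1$-bounded, for which $|\Lambda_k|\gtrsim1$. We always argue for $f_1$. The other entries are treated in the same way, after permuting the pairs or exchanging $\ell_1$ and $\ell_2$.

\subsection{Control by a Gowers norm}

\begin{lemma}\label{lem:stash}
Suppose that every active function correlates with a member of a class $\mathcal F$ of $1$-bounded functions. In a tuple with $|\Lambda_k|\gtrsim1$, any entry can then be replaced by $1_{[N]}\Phi$, for some $\Phi\in\mathcal F$, so that $|\Lambda_k|\gtrsim1$ still holds.
\end{lemma}

\begin{proof}
As a function of that entry $u$, the form equals $C\langle u,\mathcal D\rangle$ for some function $\mathcal D$ on $[N]$, which is $1$-bounded by \eqref{eq:spread}. By Cauchy--Schwarz, $\langle\mathcal D,\mathcal D\rangle\gtrsim1$. Thus $\mathcal D$ is active, and it correlates with some $\Phi\in\mathcal F$.
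\end{proof}

We need one algebraic observation. If $\kappa,\rho\in\Z[J]$ are treated as variables, then any two of the four rows of $\kappa\rho$ and $\kappa\bar\rho$ have a determinant that is a nonzero homogeneous polynomial. For a first row and a second row, set $\kappa=\rho=1$. In the remaining cases, with $\rho=r_1+r_2J$, the determinant is $\pm4\qc r_1r_2\det\kappa$ or $\pm4\qa r_1r_2\det\kappa$.

\begin{lemma}\label{lem:initial}
Every active function $f$ satisfies $\|f\|_{U^{2k-1}}\gtrsim1$.
\end{lemma}

\begin{proof}
For $2\le j\le2k$, let $v_j$ generate the kernel of $L_j$ in $\Z^2$. Then $|v_j|\asymp H^k$. By the observation above, $d_j=L_1v_j=\pm\det(L_1,L_j)$ is a nonzero form of degree $2k$ in the coordinates of the $\gamma_i$.

For many tuples, the expression inside $\E'$ in \eqref{eq:Lambda} is $\gtrsim1$ in absolute value. By Lemma~\ref{lem:typical}, we may assume that all $|d_j|\gtrsim H^{2k}$. Replace $z$ by $z+\sum_jt_jv_j$ and average over $1\le t_j\le N/H^{2k}$. The variable $z$ is still confined to a square of side $O(N/H^k)$, and the factor $f_j$ is independent of $t_j$. By \eqref{eq:spread} and Lemma~\ref{lem:box}(b), $\|f_1\|_{(d_2,\ldots,d_{2k})}\gtrsim1$. Now apply Lemma~\ref{lem:concat}.
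\end{proof}

\subsection{Lowering the degree}
Control by $U^s$ lets us pass from $2k$ linear forms to four. For $\mathbf n\in\Z^{s-1}$ and $j=1,2$, put
\[
K_j(\mathbf n)=\frac1N\sum_x\Delta_{\mathbf n}f_j(x).
\]
Let $m=k+2^s-3$ and $Y=N/H^{m+2}$. Given a coprime $(m+2)$-tuple from $\G$, let $\kappa$ be the product of its first $m$ entries. Let $\rho=\bar\gamma\gamma'$, where $\gamma,\gamma'$ are its last two entries. Probabilities involving $\kappa$ and $\rho$ refer to the underlying tuple.

For the rest of this section, $L_1,L_2$ denote the rows of $\kappa\rho$, and $L_3,L_4$ the rows of $\kappa\bar\rho$. We write $L_j\bh=(L_jh_1,\ldots,L_jh_{s-1})$.

\begin{proposition}\label{prop:four}
Let $3\le s\le2k-1$, and suppose that every active function has $U^s$ norm $\gtrsim1$. If $|\Lambda_k(f_1,\ldots,f_{2k})|\gtrsim1$, then for many $(\kappa,\rho)$,
\begin{equation}\label{eq:four}
\left|\E_\bh\,K_1(L_1\bh)K_2(L_2\bh)\overline{K_1(L_3\bh)K_2(L_4\bh)}\right|\gtrsim1,
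\end{equation}
where $h_1,\ldots,h_{s-1}$ are uniform in $[-CY,CY]^2$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:box}(a) and~\ref{lem:stash}, we may take $f_j=1_{[N]}\Phi_j$ for $j\ge3$, with $\Phi_j$ of type $(1,\ldots,1)$. The support of $F=f_1\otimes f_2$ already confines all arguments to $[-CN,CN]$. On that interval, $1_{[N]}$ is a combination of linear phases of total weight $O(\log N)$. So we may drop these cutoffs after changing the $\Phi_j$.

Put $\Gamma'=\gamma_2\cdots\gamma_k$ and $Z=N/H^{k-1}$. Writing $w=\Gamma'z$, we obtain
\[
\E'_{\gamma_2,\ldots,\gamma_k}\Big|Z^{-2}\sum_{z\in\Z^2}\Theta(z)G(z)\Big|\gtrsim1,
\qquad
\Theta(z)=\E'_\gamma(\det\gamma)1_{z\in\gamma\Z^2}F(\theta_\gamma\Gamma'z).
\]
In $\Theta$, only those $\gamma$ with $\gcd(\det\gamma,\det\Gamma')=1$ contribute. The function $G$ is a product of the $\Phi_j$ composed with integer linear forms. Hence $G(z_1+\cdots+z_s)$ is a convex combination of products $b_1\cdots b_s$ with $b_i$ independent of $z_i$.

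The function $\Theta$ is supported in $|z|\ll Z$. Let $z_2,\ldots,z_s$ range over a square of side $Z$, and $z_1$ over a sufficiently large square of side $O(Z)$. Embed these squares in $(\Z/M\Z)^2$ with $M\asymp Z$, as in Lemma~\ref{lem:box}(b). Then \eqref{eq:boxcs} gives
\begin{equation}\label{eq:cubes}
\E'_{\gamma_2,\ldots,\gamma_k}Z^{-2(s+1)}\sum_{z,h_1,\ldots,h_s}\Delta_\bh\Theta(z)\gtrsim1.
\end{equation}

Expand \eqref{eq:cubes}, with a separate $\gamma_\omega$ at each vertex $z_\omega=z+\omega\cdot\bh$. We first discard the tuples $(\gamma_\omega)$ that are not coprime. Cubes with some $Q(z_\omega)=0$ contribute at most $H^{O(1)}/Z$. Every other cube has total weight $\lesssim1$ by (D), because $\det\gamma_\omega\mid Q(z_\omega)$. A tuple that is not coprime occurs only if some prime $H^{c_0}\le p\ll H^2$ divides $Q$ at two vertices. Any two vertices are independent modulo $p$, so the proportion of such cubes is $O(\sum_{p\ge H^{c_0}}p^{-2})$. This is negligible.

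For a coprime tuple, put $\Pi=\prod_\omega\gamma_\omega$. The conditions $z_\omega\in\gamma_\omega\Z^2$ define a lattice of index $\det\Pi$ containing $(\Pi\Z^2)^{s+1}$. Split it into cosets of the latter. Up to a factor $\asymp1$, the contribution of the tuple is an average of expressions
\begin{equation}\label{eq:inner}
Y^{-2(s+1)}\sum_{y,h_1,\ldots,h_s}\prod_\omega\mathcal C^{s-|\omega|}G_\omega(y+\omega\cdot\bh),
\qquad G_\omega(y)=F\big(\theta_{\gamma_\omega}\Gamma'(c_\omega+\Pi y)\big),
\end{equation}
with $c_\omega\in\gamma_\omega\Z^2$. Each $G_\omega$ is $1$-bounded and has support of diameter $O(Y)$. For two such functions, put
\[
[G,G']=Y^{-2(s+1)}\sum_{h_1,\ldots,h_{s-1}}\Big(\sum_y\Delta_\bh G(y)\Big)\overline{\Big(\sum_y\Delta_\bh G'(y)\Big)}.
\]
This is a normalization of $\sum_t\|G\,\overline{G'(\cdot+t)}\|_{U^{s-1}(\Z^2)}^{2^{s-1}}$, so $0\le[G,G']\ll1$. Apply the Gowers--Cauchy--Schwarz inequality for each fixed $h_s$, and then H\"older's inequality in $h_s$. This bounds \eqref{eq:inner} by
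\[
\prod_{\omega\in\{0,1\}^{s-1}}[G_{\omega0},G_{\omega1}]^{1/2^{s-1}}.
\]
Thus $[G_{0\cdots00},G_{0\cdots01}]\gtrsim1$ on average.

Let $\gamma,\gamma'$ be the elements at these two vertices, and let $\kappa$ be the product of $\Gamma'$ and the other $\gamma_\omega$. The two functions have the form $F(w_0+\kappa\rho y)$ and $F(w_1+\kappa\bar\rho y)$. Hence, on average,
\[
\Big|\E_\bh\,\Av_{w_0+\kappa\rho\Z^2}(\Delta_{L_1\bh}f_1\otimes\Delta_{L_2\bh}f_2)\;
\overline{\Av_{w_1+\kappa\bar\rho\Z^2}(\Delta_{L_3\bh}f_1\otimes\Delta_{L_4\bh}f_2)}\Big|\gtrsim1.
\]
Replacing both cosets by $\Z^2$ gives \eqref{eq:four}. By \eqref{eq:spread}, the mean error in doing so is
\[
\ll N^{-(s-1)}\sum_{\mathbf n\in(-N,N)^{s-1}}\E'\big(\mathcal E(\kappa\rho,\Delta_{\mathbf n}f_1)+\mathcal E(\kappa\bar\rho,\Delta_{\mathbf n}f_1)\big).
\]
This is negligible by Lemma~\ref{lem:lattice}.
\end{proof}

\begin{corollary}\label{cor:U3}
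Every active function $f$ satisfies $\|f\|_{U^3}\gtrsim1$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:initial}, it suffices to pass from $U^s$ to $U^{s-1}$ when $s\ge4$. Let $v_1,v_2,v_3$ generate the kernels of $L_2,L_3,L_4$, and put $v_i=v_1$ for $3<i\le s-1$. Each $d_i=L_1v_i$ is a nonzero form of degree $2(m+2)$. By Lemma~\ref{lem:typical}, many $(\kappa,\rho)$ satisfy both \eqref{eq:four} and $|d_i|\gtrsim H^{2(m+2)}$ for all $i$.

In \eqref{eq:four}, replace $h_i$ by $h_i+t_iv_i$ and average over $1\le t_i\le N/H^{2(m+2)}$. We may enlarge $C$ to allow this, since the summand is supported in $|\bh|\ll Y$. Each of the last three factors is independent of one of $t_1,t_2,t_3$.

Now expand the first factor. It is an average over $x\in[N]$ of
\[
f_1\Big(x+\sum_iL_1h_i+\sum_id_it_i\Big)
\]
times factors that are each independent of some $t_i$. Lemma~\ref{lem:box}(b) gives $\|f_1\|_{(d_1,\ldots,d_{s-1})}\gtrsim1$. Lemma~\ref{lem:concat} then gives $\|f_1\|_{U^{s-1}}\gtrsim1$.
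\end{proof}

\subsection{Approximately affine frequencies}
Let $(x,\xi)$ be a random element of $\Z^n\times\T$, where $n\le2$. Assume that $|x|\ll X$ for some $X\ge N^c$, and that $x$ has point probabilities $\lesssim X^{-n}$. For an integer $t$, say that $t\xi$ is \emph{$\eps$-affine} on an event if some real affine function $A$ satisfies $\|t\xi-A(x)\|\lesssim\eps$ throughout that event.

\begin{lemma}\label{lem:lift}
\emph{(a)} If $0<|t|\lesssim1$ and $t\xi$ is $\eps$-affine on a large event, then $\xi$ is $\eps$-affine on a large subevent.

\emph{(b)} Suppose that, on a large event, $\xi$ is $\eps_0$-affine and $t\xi$ is $\eps$-affine. If $t\ne0$ and $|t|\eps_0+\eps$ is negligible, then $\xi$ is $(\eps/|t|)$-affine on a large subevent.

\emph{(c)} Let $\eps$ be negligible and $N^c\le T\le N$. Suppose that, for $\gtrsim T$ integers $|t|\ll T$, the variable $t\xi$ is $\eps$-affine on a large event $E_t$. Then $\xi$ is $(\eps/T)$-affine on a large event.
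\end{lemma}

\begin{proof}
(a) The difference $\xi-A(x)/t$ is within $\lesssim\eps$ of $t^{-1}\Z/\Z$. Fix the most likely nearest point.

(b) Write $\xi=A_0(x)+\nu$ modulo $1$, with $\nu$ real and $|\nu|\lesssim\eps_0$. Let $A$ approximate $t\xi$. Then $\|(A-tA_0)(x)\|$ is negligible at $\gtrsim X^n$ points. Apply (V) along a line in each coordinate direction. We obtain $q\lesssim1$ with the following property: on each residue class modulo $q$ that meets the event, $A-tA_0$ agrees modulo $1$ with a real affine function $B$ that is negligible for $|x|\ll X$.

Restrict to the most likely class. There $\|t\nu-B(x)\|\lesssim\eps$. Both terms are negligible, so $|t\nu-B(x)|\lesssim\eps$. Hence $A_0+B/t$ is the required function.

(c) For some $\eta\gtrsim1$, there is a large event $E$ on which at least $\eta T$ of the $E_t$ occur. Let $C\eta^{-2}\le T'\le T$, and cut the range of $t$ into blocks of length $T'$. There are $O(TT')$ pairs $t,t'$ in a common block. By Cauchy--Schwarz, every outcome in $E$ lies in $E_t\cap E_{t'}$ for $\gg\eta^2TT'$ of these pairs. At least half of those have $|t-t'|\gg\eta^2T'$.

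Consequently, every large subevent of $E$ has a further large subevent on which $t''\xi$ is $\eps$-affine, for some integer $t''$ with $T'\lesssim|t''|\le T'$.

Use this first with $T'=\lceil C\eta^{-2}\rceil$. By (a), $\xi$ is $\eps$-affine on a large subevent. Now choose a fixed integer $l$ with $T^{1/l}\le\eps^{-1/2}$, and use $T'=\lfloor T^{j/l}\rfloor$ for $j=1,\ldots,l$ in turn. By (b), after the $j$th step $\xi$ is $(\eps T^{-j/l})$-affine on a large subevent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}}
By Corollary~\ref{cor:U3} and Proposition~\ref{prop:four}, inequality \eqref{eq:four} holds with $s=3$ for many $(\kappa,\rho)$. Put $u_1=u_3=f_1$ and $u_2=u_4=f_2$. The measure
\[
d\mu_{j,x}(\xi)=N|\widehat{\Delta_xu_j}(\xi)|^2\,d\xi
\]
on $\T$ has mass at most $1$, and
\begin{equation}\label{eq:sym}
K_j(x,y)=\int e(\xi y)\,d\mu_{j,x}(\xi)=\int e(\zeta x)\,d\mu_{j,y}(\zeta)\qquad(j=1,2).
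\end{equation}

\medskip\noindent\textbf{Step 1: A relation between large frequencies.}
Insert \eqref{eq:sym} in \eqref{eq:four}, write $h=h_1$, and sum the geometric series in $h_2$. For many $(\kappa,\rho,h)$, the product of the four measures $\mu_{j,L_jh}$ gives mass $\gtrsim1$ to the set of $(\xi_1,\ldots,\xi_4)$ with
\begin{equation}\label{eq:relation}
\|\xi_1L_1+\xi_2L_2-\xi_3L_3-\xi_4L_4\|\lesssim1/Y.
\end{equation}

Any three of the $\xi_j$ determine the fourth to within $\lesssim1/N$. Indeed, suppose that $\|\zeta L_j\|\lesssim1/Y$. As $L_j$ is primitive, B\'ezout's identity gives $\|\zeta\|\lesssim H^{m+2}/Y$. Multiplication by $L_j$ then causes no wraparound, so $\|\zeta\|\lesssim1/(H^{m+2}Y)=1/N$.

Hence the part of the set on which $|\widehat{\Delta_{L_jh}u_j}(\xi_j)|<\tau$ for some $j$ has mass $\lesssim\tau^2$. For a sufficiently small $\tau\gtrsim1$, we may therefore choose, for each of these triples, a solution of \eqref{eq:relation} at which all four coefficients are at least $\tau$. Round the $\xi_j$ to multiples of $1/M$, where $M$ is a prime between $10N/\tau$ and $20N/\tau$. This preserves \eqref{eq:relation}, and the coefficients remain at least $\tau/2$.

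\medskip\noindent\textbf{Step 2: Approximate additivity.}
By Parseval's identity, the pair $(L_jh,\xi_j)$ takes $\lesssim N$ values. So at least half the mass of our large event is carried by values of probability $\gtrsim1/N$. By \eqref{eq:spread}, these values have $\gtrsim N$ distinct first coordinates. Choose one value over each first coordinate, apply (G) to obtain a graph $X_j$, and keep only the triples with $(L_jh,\xi_j)\in X_j$. The event is still large.

Do this for $j=1,\ldots,4$ in turn. We obtain functions $\phi_j:S_j\to\T$ such that \eqref{eq:relation} holds with $\xi_j=\phi_j(L_jh)$ for many triples. Moreover,
\begin{equation}\label{eq:fibre}
\#\{\phi_j(x+t)-\phi_j(x):x,x+t\in S_j\}\lesssim1\quad\text{for every }t.
\end{equation}
Indeed, as $v$ runs over this set, the translates $X_j+(t,v)$ are disjoint subsets of $X_j+X_j-X_j$.

\medskip\noindent\textbf{Step 3: Varying the rotation.}
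Fix one of the many $(\kappa,h)$ for which many $\rho=r_1+r_2J$ remain, and put $d=\det\kappa$. By (D), each $\rho$ arises from $\lesssim1$ pairs $(\gamma,\gamma')$. So the remaining $(r_1,r_2)$ form a set $E$ of size $\gtrsim H^4$ in the box $|r_1|,|r_2|\ll H^2$.

Regard $\xi=(\xi_1,\xi_2)$ and $\xi'=(\xi_3,\xi_4)$ as row vectors depending on $(r_1,r_2)\in E$, and put
\[
U=d(\xi-\xi'),\qquad V=d(\xi+\xi')J.
\]
The vector in \eqref{eq:relation} is $\xi\kappa\rho-\xi'\kappa\bar\rho$. Multiplying it by $\bar\kappa$ gives
\begin{equation}\label{eq:UV}
\|r_1U+r_2V\|\lesssim dH^2/N\quad\text{on }E.
\end{equation}

Let $E'\subseteq E$ have size $\gtrsim H^4$. For $\gtrsim H^2$ integers $t$, there are $\gtrsim H^4$ points of $E'$ whose translate by $(t,0)$ is also in $E'$. Each $L_jh$ is linear in $(r_1,r_2)$. By \eqref{eq:fibre}, we may thus assume that this translation changes $(U,V)$ by a constant $(U_t,V_t)$. Subtracting the two instances of \eqref{eq:UV} gives
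\[
\|tU+(r_1+t)U_t+r_2V_t\|\lesssim dH^2/N.
\]
By Lemma~\ref{lem:lift}(c), either coordinate of $U$ is $(d/N)$-affine on a subset of $E'$ of size $\gtrsim H^4$. Translations by $(0,t)$ give the same conclusion for $V$.

After four such restrictions, all coordinates of $U$ and $V$ are $(d/N)$-affine. Since $2Dd\,\xi=DU+VJ$, Lemma~\ref{lem:lift}(a) shows that $d\xi_1$ is $(d/N)$-affine on $\gtrsim H^4$ points. Fix a popular value of $r_2$ and write $r=r_1$. Then $L_1h=a+rt$ for some integer $a$, where now $t=\ell_1\kappa h$. We have shown that
\begin{equation}\label{eq:line}
d\,\phi_1(a+rt)\text{ is $(d/N)$-affine in $r$ on a set of $\gtrsim H^2$ integers }|r|\ll H^2.
\end{equation}

\medskip\noindent\textbf{Step 4: Removing the factor $d$.}
Given $\kappa$, the integer $t=\ell_1\kappa h$ has size $O(N/H^2)$ and point probabilities $O(H^2/N)$. So there are $\gtrsim N/H^2$ values of $t$ for each of which \eqref{eq:line} holds with many $\kappa$.

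Fix such a $t$. By Cauchy--Schwarz, for many pairs $\kappa,\kappa'$ the two sets in \eqref{eq:line} share $\gtrsim H^2$ integers. Choose such a pair whose determinants $d,d'$ are coprime, and let $a,a'$ be the two base points. By \eqref{eq:fibre}, we may restrict $r$ so that $\phi_1(a'+rt)-\phi_1(a+rt)$ is constant.

B\'ezout's identity now shows that $\phi_1(a+rt)$ is $(dd'/N)$-affine. Lemma~\ref{lem:lift}(b), with multiplier $d$, makes it $(1/N)$-affine on $\gtrsim H^2$ integers. By pigeonholing the error, we may assume that it is at most $\tau/(100N)$. Hence there are real numbers $\alpha_t,\beta_t$ with
\begin{equation}\label{eq:prog}
\E_{|r|\le CH^2}\big|\widehat{\Delta_{a+rt}f_1}(\alpha_t+\beta_tr)\big|^2\gtrsim1.
\end{equation}

\medskip\noindent\textbf{Step 5: From short progressions to a global phase.}
Fourier inversion and \eqref{eq:sym} give
\[
|\widehat{\Delta_xf_1}(\xi)|^2=\frac1N\sum_y\int e(\zeta x-\xi y)\,d\mu_{1,y}(\zeta).
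\]
Let $\mu$ be the measure on pairs $(y,\zeta)$ that appears on the right. It is supported on $|y|<N$, has mass $O(1)$, and gives mass at most $1/N$ to each $y$. Insert this formula in \eqref{eq:prog} and sum over $r$. We find that
\[
\mu\{(y,\zeta):\|t\zeta-\beta_ty\|\lesssim H^{-2}\}\gtrsim1
\]
for $\gtrsim N/H^2$ integers $|t|\ll N/H^2$.

Apply Lemma~\ref{lem:lift}(c) to the normalization of $\mu$. There are $\alpha,\beta$ such that $\|\zeta-2\alpha y-\beta\|\lesssim1/N$ on a set of measure $\gtrsim1$. After adjusting $\beta$, it follows that
\[
\frac1N\sum_y|\widehat{\Delta_yf_1}(2\alpha y+\beta)|^2\gtrsim1.
\]
Put $v(n)=f_1(n)e(-\alpha n^2)$. By Parseval's identity, the left side equals
\[
\frac1N\sum_y|\widehat{\Delta_yv}(\beta)|^2=N\int|\widehat v(\zeta)|^2|\widehat v(\zeta-\beta)|^2\,d\zeta\le\sup_\zeta|\widehat v(\zeta)|^2.
\]
Thus $f_1$ correlates with a quadratic phase. \qed

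\section{Positivity of the counting operator}\label{sec:pos}

We prove both inequalities of Proposition~\ref{prop:pos} at once. Consider the following two settings.
\begin{itemize}
\item[(I)] $\gamma_0=1$, and $F_0$ is the indicator of a square $[-CN,CN]^2$ that contains $\theta_\gamma^{-1}[N]^2$ for every $\gamma\in\G$.
\item[(II)] $\gamma_0$ is uniform in $\G$, and $F_0=1_{A_1\times A_2}$.
\end{itemize}
Put $\theta_0=\theta_{\gamma_0}$, $\delta_0=\Av_{\Z^2}F_0$, and $\Xi=\bar\gamma_0\gamma_1\cdots\gamma_m$. Define
\[
\Lambda_m^*(F_1,\ldots,F_m)=\E'\Av_{w\in\Xi\Z^2}F_0(w)\prod_{i=1}^mF_i(\theta_i\theta_0^{-1}w).
\]
This equals $\Lambda_m(F_1,\ldots,F_m)$ in setting (I), and $\Lambda_{m+1}(F_0,\ldots,F_m)$ in setting (II). For $2m$-tuples $\bff,\bff'$ of functions on $[N]$, put
\[
B(\bff,\bff')=\delta_0\Lambda_{2m}^*(\bff,\overline{\bff'})-\Lambda_m^*(\bff)\overline{\Lambda_m^*(\bff')}.
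\]
Then $B(\bff',\bff)=\overline{B(\bff,\bff')}$. It suffices to prove that $B(\bff,\bff)\ge-O(N^{-c})$ for all $1$-bounded $\bff$.

\subsection{Quadratic phases}
For $P(x,y)=\alpha_1x^2+\alpha_2y^2+\beta_1x+\beta_2y$, put $E_P=1_{[N]^2}e(P)$. Call $P$ \emph{$X$-major} if there is $1\le q\le X$ such that every degree $l$ coefficient $\lambda$ of $P-(\alpha_1/\qa)Q$ satisfies $\|q\lambda\|\le XN^{-l}$.

\begin{lemma}\label{lem:major}
If $|\Lambda_m^*(E_{P_1},\ldots,E_{P_m})|\gtrsim1$, then every $P_i$ is $X$-major for some $X\lesssim1$.
\end{lemma}

\begin{proof}
In setting (II), Theorem~\ref{thm:inverse} and Lemma~\ref{lem:stash} allow us to replace $F_0$ by some $E_{P_0}$. So we may assume that $|\Lambda_k(E_{P_1},\ldots,E_{P_k})|\gtrsim1$. By symmetry it suffices to treat $P_1$, whose coefficients we denote as above.

The phase $\Phi(\boldsymbol\gamma;z)=\sum_iP_i(\theta_i\Gamma z)$ is a polynomial in $z$ and the coordinates of the $\gamma_i$. For each tuple, $z$ ranges over a convex polygon within $|z|\ll Z=N/H^k$. Approximate these polygons by squares of side $\gtrsim Z$ from one fixed grid, and select one square $S$ by pigeonholing. Enlarge $\G^k$ to $[2H]^{2k}$ and apply Cauchy--Schwarz. This gives
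\[
\E_{\boldsymbol\gamma\in[2H]^{2k}}\E_{z,z'\in S}\,e\big(\Phi(\boldsymbol\gamma;z)-\Phi(\boldsymbol\gamma;z')\big)\gtrsim1.
\]

For $l=1,2$, the part $\Phi^{(l)}$ of degree $l$ in $z$ has degree $l$ in each $\gamma_i$. By (W), some $q\lesssim1$ satisfies $\|q\Phi^{(l)}\|\lesssim N^{-l}$ at all bounded integer points. For $\gamma=1+J$, we have
\[
\Phi^{(l)}(1,\ldots,1;\gamma z)-\Phi^{(l)}(\gamma,1,\ldots,1;z)=P_1^{(l)}(\gamma z)-P_1^{(l)}(\bar\gamma z).
\]
For $l=1$ this is $2(\beta_1,\beta_2)Jz$, and $J$ is invertible. For $l=2$ and $z=(x,y)$, it is
\[
4\alpha_1\qb x^2+8(\alpha_1\qc-\alpha_2\qa)xy-4\alpha_2\qb y^2.
\]
The quadratic part of $\qa P_1-\alpha_1Q$ is $-\alpha_1\qb xy-(\alpha_1\qc-\alpha_2\qa)y^2$. The conclusion follows on multiplying $q$ by a fixed integer.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $\alpha\in\R$ and $1\le q\lesssim1$. For each tuple $(\gamma_0,\ldots,\gamma_m)$, let $W$ be a product of three $1$-bounded functions: the indicator of a convex polygon, a $q\Z^2$-periodic function, and a function with Lipschitz constant $\lesssim1/N$ on $|w|\ll N$. Then
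\[
\E'\left|(\Av_{\Xi\Z^2}-\Av_{\Z^2})\big(F_0\,W\,e(\alpha Q)\big)\right|
\]
is negligible.
\end{lemma}

\begin{proof}
Suppose that it is $\gtrsim1$. Tile $[-CN,CN]^2$ by squares of side $\eta N$, with $\eta\gtrsim1$ sufficiently small, and split each square into classes modulo $q$. The boundary of the polygon meets $O(1/\eta)$ squares. Hence replacing $W$ by a constant on each cell changes both averages by $\lesssim\eta$. There are $\lesssim1$ cells, and each is a product set. Selecting one, we obtain
\begin{equation}\label{eq:twist}
\E'\left|(\Av_{\Xi\Z^2}-\Av_{\Z^2})\big(u(x)v(y)e(\beta xy)\big)\right|\gtrsim1,
\end{equation}
where $\beta=\alpha\qb$ and the $1$-bounded functions $u,v$ do not depend on the tuple.

For many tuples, one of the two averages is $\gtrsim1$ in absolute value. Both lattices are unions of cosets of $d\Z^2$, where $d=\det\Xi$, so the same is true on one such coset. Two applications of Cauchy--Schwarz remove $u$ and $v$. Then (W) gives $\|q'\beta d^2\|\lesssim d^2/N^2$ for some $q'\lesssim1$.

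Choose two of these tuples with the same $q'$ and coprime values of $d$. B\'ezout's identity gives $\|q'\beta\|\lesssim H^{O(1)}/N^2$. Multiplication by $d^2$ then causes no wraparound, so $\|q'\beta\|\lesssim N^{-2}$. Thus $e(\beta xy)$ is itself a weight of the same kind as $W$. Repeating the tiling gives \eqref{eq:twist} with $\beta=0$, which contradicts Lemma~\ref{lem:lattice}.
\end{proof}

Call a function \emph{structured} if it is a linear combination of functions $1_{[N]}(n)e(\alpha n^2+\beta n)$ whose coefficients have total absolute value $\lesssim1$.

\begin{lemma}\label{lem:structured}
No tuple $\bff$ of structured functions satisfies $-B(\bff,\bff)\gtrsim1$.
\end{lemma}

\begin{proof}
Suppose that $B(\bff,\bff)\le-\eta$ with $\eta\gtrsim1$. Expand each $F_i=f_{2i-1}\otimes f_{2i}$ in the functions $E_P$. By Lemma~\ref{lem:major} and uniformity, there is $X\lesssim1$ such that deleting all $P$ that are not $X$-major changes $B$ by at most $\eta/2$. Delete them.

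Each remaining $P$ has the form $\alpha Q+P'+P''$. Here $P'$ has coefficients in $q^{-1}\Z$ for some $q\lesssim1$, and the degree $l$ coefficients of $P''$ are $\lesssim N^{-l}$. The matrix $\vartheta=\theta_\gamma\theta_0^{-1}$ has bounded entries. Their denominators have no prime factor below $H^{c_0}$, so $\vartheta$ acts on $(\Z/q\Z)^2$. For every $w\in\Z^2$, we may therefore define
\[
E_P^\vartheta(w)=1_{(0,N]^2}(\vartheta w)\,e\big(\alpha Q(w)+P'(\vartheta w\bmod q)+P''(\vartheta w)\big).
\]
This equals $E_P(\vartheta w)$ whenever $\vartheta w\in\Z^2$. Define $F_i^\vartheta$ by applying this to each term of our expansion, and put
\[
\Psi_i(\gamma_0,w)=\E_{\gamma\in\G}F_i^{\theta_\gamma\theta_0^{-1}}(w),\qquad\Psi=\Psi_1\cdots\Psi_m.
\]

Apply Lemma~\ref{lem:twist} to each term of $\Lambda_m^*$ and $\Lambda_{2m}^*$. It replaces the lattice by $\Z^2$ with negligible error. We may then drop the coprimality condition, again with negligible error. For fixed $\gamma_0$ and $w$, the average over the other $\gamma_i$ now factorizes. Hence, up to negligible errors,
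\[
\Lambda_m^*=\E_{\gamma_0}\Av_{\Z^2}(F_0\Psi),\qquad\Lambda_{2m}^*=\E_{\gamma_0}\Av_{\Z^2}(F_0|\Psi|^2).
\]
Since $F_0\ge0$, Cauchy--Schwarz gives $\delta_0\Lambda_{2m}^*-|\Lambda_m^*|^2\ge-O(N^{-c})$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}
If the proposition fails, then along some sequence a $1$-bounded tuple satisfies $-B(\bff,\bff)\gtrsim1$. Consider any tuple with this property whose entries have supremum norm $\lesssim1$. We show that any one entry $f_j$ can be replaced by a structured function without losing the property. After $2m$ replacements, this contradicts Lemma~\ref{lem:structured}.

Let $b(u,v)$ be the Hermitian form obtained from $B(\bff,\bff)$ by putting $u$ and $v$ in the two positions of $f_j$. Write $\Lambda_{2m}^*$ in the form \eqref{eq:Lambda}, and let $x,x'\in[N]$ be the arguments of $u$ and $\bar v$ in a term. Let $b_0$ be the Hermitian form obtained by deleting the terms with $x=x'$ or $Q(z)=0$. For each tuple, the deleted $z$ lie on $O(1)$ lines. So $b-b_0$ is negligible on functions of supremum norm $\lesssim1$.

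We claim that
\begin{equation}\label{eq:kernel}
|b_0(u,v)|\le K\|u\|_1\|v\|_1\quad\text{for all }u,v,\qquad\text{where }K\lesssim1.
\end{equation}
For the product of the two forms $\Lambda_m^*$, this follows from \eqref{eq:spread}. For $\Lambda_{2m}^*$, each term has weight $\lesssim N^{-2}$, so it suffices to show that each pair $x\ne x'$ occurs in $\lesssim1$ terms.

Suppose that $j$ is odd; the even case is symmetric. The term contains points $(x,y)$ and $(x',y')$ with $Q(x,y)=Q(x',y')$, so
\[
(2\qc y+\qb x)^2-(2\qc y'+\qb x')^2=D(x^2-x'^2)\ne0.
\]
By (D), there are $\lesssim1$ choices of $y$. The value $Q(x,y)=(\det\Gamma)Q(z)\ne0$ then leaves $\lesssim1$ choices for the term. This proves \eqref{eq:kernel}.

Since $-b_0(f_j,f_j)\gtrsim1$, the form $b_0$ has an eigenvalue $-\lambda$ with $\lambda\gtrsim1$. Let $\varphi$ be a corresponding eigenvector, so that
\[
\|\varphi\|_2=1,\qquad b_0(u,\varphi)=-\lambda\langle u,\varphi\rangle\quad\text{for all }u.
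\]
By \eqref{eq:kernel}, we have $\lambda\le K$ and $\|\varphi\|_\infty\le K/\lambda\lesssim1$. Put $\eps=\lambda/(6K)\gtrsim1$.

Let $\|u\|_*$ be the supremum of $|\langle u,e(\alpha n^2+\beta n)\rangle|$ over $\alpha,\beta$. If $u$ is $1$-bounded and $|\langle u,\varphi\rangle|\ge\eps$, then $|b(u,\varphi)|\gtrsim1$. After rescaling the other functions, Theorem~\ref{thm:inverse} applies to one of the two parts of $b$. Hence there is $\tau\gtrsim1$ such that $\|u\|_*\ge\tau$ for every such $u$.

Let $\mathcal A$ be the absolutely convex hull of the quadratic phases on $[N]$. We claim that $\|\varphi-\psi\|_1\le\eps$ for some $\psi\in\tau^{-1}\mathcal A$. Otherwise, the Hahn--Banach theorem gives a function $u$ with $\|u\|_\infty=1$ and
\[
|\langle u,\varphi\rangle|>\eps+\tau^{-1}\|u\|_*.
\]
Then $\|u\|_*\ge\tau$, so $|\langle u,\varphi\rangle|>1$. This is impossible, as $\|\varphi\|_1\le1$.

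The function $\psi$ is structured, and \eqref{eq:kernel} gives
\[
b_0(\psi,\psi)\le-\lambda+K(2\eps+\eps^2)\le-\lambda/2.
\]
Since $\|\psi\|_\infty\lesssim1$, it follows that $-b(\psi,\psi)\gtrsim1$. This is the required replacement. It completes the proof of Proposition~\ref{prop:pos}, and hence of Theorems~\ref{thm:count} and~\ref{thm:main}. \qed

\section{Concluding remarks}\label{sec:end}

Our argument does not determine the best exponent in Theorem~\ref{thm:main}. The construction behind \eqref{eq:lower} shows that $c_g\le1/(2g+1)$, while our repeated use of Cauchy--Schwarz gives a far smaller constant. It would be interesting to know whether one can take $c_g\gg1/g$.

The bound \eqref{eq:old} for Sidon sets is a special case of \cite[Theorem 1.1]{CMPSY}. That theorem applies to any Sidon set in $[N]$ occupying at most $\alpha p$ classes modulo every prime $p$, where $\alpha<1$. We have not obtained a power saving in that generality, because our proof needs the rotations of a quadratic form. By completing the square, Theorem~\ref{thm:main} does extend to the values of any fixed rational quadratic polynomial, which are the known extremal examples for the large sieve. Whether Theorem~\ref{thm:count} extends to norm forms of degree at least three is also left open.

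\end{document}
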